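\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,total={6.5in,10in}]{geometry}
\usepackage{amsmath,amssymb,amsthm,multicol,hyperref}
\allowdisplaybreaks
\newcommand{\dd}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Zr}{\mathrm{Z}^{\mathrm{red}}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\title{The soliton mass of the subcritical sine-Gordon model}
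\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the ground state energies of the topological sectors of the massless sine-Gordon model on a large circle for every $\beta<8\pi$, including the range $4\pi\leqslant\beta<8\pi$ where the vacuum energy diverges. They are given by the Destri--de Vega equation. As a consequence, the soliton mass, the soliton-soliton scattering phase and the bulk energy take their predicted values.
\end{abstract}

\begin{multicols}{2}
\tableofcontents
\end{multicols}

\section{Introduction}

\subsection{Initial remarks}

For $\beta<4\pi$, Wick ordering suffices to construct the sine-Gordon model \cite{Fro}. For $4\pi\leqslant\beta<8\pi$ the vacuum energy diverges, at more and more orders as $\beta$ grows. Stability in this range goes back to \cite{NRS}. Finite-volume constructions covering all of it were given by Pelai\v{c} \cite{Pel}, building on \cite{BY,DH}, and by Bonnefont, Rajam\"aki and Vargas \cite{BRV}; see also \cite{Mey}.

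Much of the interest in the model comes from the expectation that, without a bare mass, it is exactly solvable. There are predictions for the scattering amplitudes \cite{ZZ}, for the soliton mass as a function of the coupling \cite{Zam}, and for the finite-volume energies \cite{DdV92,DdV97,FRT}; the integral equation for the latter has a lattice precursor in \cite{KBP}. These predictions rest on bootstrap hypotheses or on conjectural scaling limits. The point $\beta=4\pi$ was treated rigorously by Bauerschmidt and Webb \cite{BW} through free fermions. We know of no proof of any of the predictions for $4\pi<\beta<8\pi$, and this range is our goal.

We reach it by analytic continuation in $\beta$. We run the renormalization group at complex $\beta$ and prove that the ground state stays simple when the cutoff is removed. It follows that the renormalized energies are analytic across all the collapse thresholds. At small $\beta$ we identify their Taylor series in the coupling by an algebraic argument.

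Several ingredients are borrowed. The renormalization group is a simplified version of that in \cite{DH,Bry,Pel}. The transfer matrix built from screening operators, its light-cone version, and the use of analyticity in the momentum to determine eigenvalues are due to Bazhanov, Lukyanov and Zamolodchikov \cite{BLZ1,BLZ2,BLZ3}; see also \cite{RT}. The link with an anharmonic oscillator is from \cite{DT,BLZ4}, and our treatment of the Bethe equations is modelled on \cite{Avi}; compare \cite{CM}.

\subsection{Structural remarks}

Section \ref{SecCont} proves analyticity in $\beta$. Section \ref{SecPert} computes the energy for $\beta<4\pi$, and Section \ref{SecRem} combines the two. The renormalization group estimates are in Appendix \ref{AppRG} and the analysis of the Bethe equations is in Appendix \ref{AppBethe}. The text says when each is needed. The constants $c,C$ may change from line to line.

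\subsection{The model}

Put
\begin{equation}
g=\frac{\beta}{8\pi}\in(0,1),\qquad \xi=\frac{g}{1-g},\qquad \rho=\frac{1}{2-2g}.
\end{equation}
Let $\Phi$ be the $\R/2\pi\Z$-valued free field with action $\frac{1}{2\beta}\int|\nabla\Phi|^2$ on a spatial circle of length $R$. We work in the sector with winding number $w\in\{0,1,2,\ldots\}$, where $\Phi(x+R)=\Phi(x)+2\pi w$. The free Hamiltonian acts on $\mathrm L^2(\R/2\pi\Z)\otimes\mathrm{Fock}$ as
\begin{equation}
H^0=\frac{2\pi}{R}\Big(2g\,\mathsf n^2+\frac{w^2}{8g}+\mathsf N+\bar{\mathsf N}-\frac1{12}\Big),
\end{equation}
where $\mathsf n\in\Z$ is conjugate to the zero mode and $\mathsf N,\bar{\mathsf N}$ are the oscillator levels. Let $\varrho_\eps$ be a standard even mollifier supported in $[-\eps,\eps]$, acting in space only, and let $\Phi_\eps=\varrho_\eps*\Phi$. Define
\begin{equation}
H^\eps=H^0-2\mu\,n_\eps^{g}\int_0^R\cos\Phi_\eps(x)\,\dd x,\qquad n_\eps=\exp\Big(-2\iint\varrho_\eps(x)\varrho_\eps(y)\log|x-y|\,\dd x\,\dd y\Big).
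\end{equation}
This is the usual normalization, in which the two-point function of the vertex operators behaves like $|x-y|^{-4g}$. Let $E^\eps_w(R)$ be the lowest eigenvalue of $H^\eps$. We take $R$ to be an integer, which by scaling loses nothing since $\mu$ is arbitrary.

For $\mu>0$, the predicted soliton mass is
\begin{equation}\label{mass}
M=\frac{2\,\Gamma(\xi/2)}{\sqrt\pi\,\Gamma(\rho)}\Big(\frac{\pi\mu\,\Gamma(1-g)}{\Gamma(g)}\Big)^{\rho}.
\end{equation}
The predicted soliton-soliton amplitude is $-e^{i\vartheta(\theta)}$, where
\begin{equation}
\vartheta(\theta)=2\pi\int_0^\theta G,\qquad G(\theta)=\frac1{2\pi}\int_\R e^{ik\theta}\frac{\sinh(\pi(\xi-1)k/2)}{2\sinh(\pi\xi k/2)\cosh(\pi k/2)}\,\dd k.
\end{equation}
The Destri--de Vega equation is the following system for a function $Z$, holomorphic near $\R$, and rapidities $\theta_1,\ldots,\theta_w$. With $\mathfrak L=\log(1+(-1)^we^{iZ})$, a small $\eta>0$ and real $\theta$,
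\begin{equation}\label{DdV}
Z(\theta)=MR\sinh\theta+\sum_{h=1}^w\vartheta(\theta-\theta_h)+2\im\int_{\R+i\eta}G(\theta-\theta')\mathfrak L(\theta')\,\dd\theta',\qquad Z(\theta_h)=\pi(2h-w-1).
\end{equation}
When $MR/(1+w)$ is large this is a contraction (Lemma \ref{contraction}). Using its fixed point, put
\begin{equation}
F_w(R)=M\sum_{h=1}^w\cosh\theta_h-\frac M\pi\im\int_{\R+i\eta}\sinh(\theta)\,\mathfrak L(\theta)\,\dd\theta.
\end{equation}

\begin{thm}\label{main}
Let $0<\beta<8\pi$. There are polynomials $c_\eps(\mu)$, independent of $R$ and $w$, such that
\begin{equation}
E_w(R)=\lim_{\eps\to0}\big(E_w^\eps(R)-R\,c_\eps(\mu)\big)
\end{equation}
exists and is real-analytic in $\mu\in\R$. There are a constant $r_\beta$ and a function $e(\mu)$ such that
\begin{equation}
E_w(R)=e(\mu)R+F_w(R)\qquad\text{whenever }\mu>0\text{ and }MR\geqslant r_\beta(1+w).
\end{equation}
Unless $\xi$ is an odd integer, $e(\mu)$ differs from $-\frac14M^2\tan\frac{\pi\xi}2$ by a polynomial in $\mu$.
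\end{thm}

The odd values of $\xi$ are exactly the collapse thresholds $\beta=8\pi(1-\frac1{2n})$. The polynomial can be absorbed into $c_\eps$.

\begin{cor}
For $0<\beta<8\pi$ and $\mu>0$, the soliton mass is given by (\ref{mass}):
\begin{equation}
\lim_{R\to\infty}\lim_{\eps\to0}\big(E_1^\eps(R)-E_0^\eps(R)\big)=M.
\end{equation}
More generally, for $MR\geqslant r_\beta(1+w)$ we have $E_w(R)-E_0(R)=M\sum_h\cosh\theta_h+O(Me^{-cMR})$, where the rapidities solve the Bethe--Yang equations
\begin{equation}
MR\sinh\theta_h+\sum_{h'}\vartheta(\theta_h-\theta_{h'})=\pi(2h-w-1).
\end{equation}
\end{cor}

\begin{proof}
By Lemma \ref{contraction}, $\mathfrak L=O(e^{-cMR\cosh\re\theta})$ on the contour. Dropping the integrals therefore moves the fixed point and $F_w/M$ by $O(e^{-cMR})$. For $w=1$ the remaining equation gives $\theta_1=0$.
\end{proof}

Here masses and scattering phases are defined through finite-volume energies. We do not construct scattering states, and we do not treat excited states within a sector, such as breathers. For small $MR$ the energies are determined by analytic continuation in $\mu$, but for $\beta\geqslant4\pi$ we do not claim that (\ref{DdV}) keeps its form there.

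\section{Continuation in \texorpdfstring{$\beta$}{beta}}\label{SecCont}

\subsection{Partition functions}

Replace $\mu$ by a bounded complex function $\zeta$ of Euclidean time, and let $\mathrm Z^\eps$ be the trace of the propagator over $[0,T]$. This is a functional integral on the $R\times T$ torus, and its Coulomb gas expansion is holomorphic in $g$ for $\re g>0$. Fix $R$, $w$, a compact interval $I\subset(0,1)$ and a bound on $\Vert\zeta\Vert_\infty$. The next proposition is proved in Appendix \ref{AppRG}.

\begin{prop}\label{UV}
Let $L$ and then $j_0$ be large integers, and let $T\geqslant1$ be a multiple of $L^{-j_0}$. For $g$ in a complex neighborhood of $I$ which does not depend on $T$ or $\eps$, we have $\mathrm Z^\eps=e^{\mathcal E}\Zr$ with $\mathcal E,\Zr$ holomorphic in $(g,\zeta)$. The following hold uniformly in small $\eps$.
\begin{enumerate}
\item[(a)] $|\Zr|\leqslant e^{CT}$, and $\Zr\geqslant c_T>0$ for real $g,\zeta$. For real $g$ and constant real $\zeta$, the upper bound persists, with the same $\mathcal E$, if any smooth real function is added to $\Phi_\eps$ inside the cosine.
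\item[(b)] $\mathcal E$ is a sum of terms, each depending on $\zeta$ only in a set of diameter at most $L^{-j_0}$. These terms vanish where $\zeta$ does, are independent of $R,T,w$, and are covariant under the symmetries of $L^{-j_0}\Z^2$. Increasing $j_0$ changes $\mathcal E$ by a bounded amount.
\item[(c)] For constant $\zeta=\mu$, the difference between $\mathcal E/RT$ and its Taylor polynomial in $\mu$ of a certain degree $n(I)$ is bounded.
\item[(d)] Let $g$ be real and let $a$ be a smooth function of time with $|a|\leqslant1$. For large $j_1$ there is a smooth Gaussian field $\psi'$ of range at most $L^{-j_1}$ with the following property. If $\Phi$ is replaced by $\Phi+\sqrt\beta a\psi'$ in the interaction and $\psi'$ is averaged over, then (b) still holds and $\mathcal E$ changes by at most $C_{j_1}$. The new $\Zr$ differs from the one for the coupling $\zeta e^{-\beta a^2/2}$ by $o(1)$ as $j_1\to\infty$.
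\end{enumerate}
\end{prop}

\subsection{The ground state is simple}

To continue the lowest eigenvalue we must exclude level crossings. The Perron--Frobenius theorem does this for $\eps>0$, but gives no uniform gap. We use (d), which says that random shifts of the field can imitate a change of the coupling.

\begin{lem}\label{simple}
For real $g\in I$ and $\mu$, the gap above the lowest eigenvalue of $H^\eps$ is bounded below as $\eps\to0$.
\end{lem}

\begin{proof}
Let $\zeta$ be a function on $[0,3]$ which equals $\mu$ outside $[1,2]$. Let $\cA(\zeta)$ be the propagator over $[0,3]$ multiplied by $e^{-\mathcal E/2}$, where $\mathcal E$ belongs to the torus with $T=6$ carrying $\zeta$ and its mirror image. By (b), the Hilbert--Schmidt inner product of two such operators is a reduced partition function. So $\cA(\zeta)$ is holomorphic in $\zeta$ and uniformly bounded. The operator $\cA(\mu)$ is a multiple of $e^{-3H^\eps}$, and its norm is bounded below by (a) with $T=3$ and $T=6$.

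Suppose that the gap tends to zero along a sequence. We pass to further subsequences without comment. In the real span of the two lowest eigenvectors, rotate the ground state until its positive and negative parts $f,f'$ both have norm $2^{-1/2}$. Since $\cA(\mu)$ preserves positivity, comparing its quadratic form on $f-f'$ and $f+f'$ gives
\begin{equation}\label{split}
\langle f,\cA(\mu)f'\rangle\to0,\qquad \langle f,\cA(\mu)f\rangle\langle f',\cA(\mu)f'\rangle\geqslant c.
\end{equation}

For smooth real $v$ supported in the time interval $(1,2)$, let $\cA_v$ be $\cA(\mu)$ with $\Phi+v$ in the interaction. By (a), $\Vert\cA_v\Vert\leqslant C$. The Cameron--Martin formula and Cauchy--Schwarz give
\begin{equation}
\langle f,\cA_vf'\rangle^2\leqslant e^{\Vert\nabla v\Vert_2^2/\beta}\langle f,\cA(\mu)f'\rangle\langle f,\cA_{2v}f'\rangle\to0.
\end{equation}
By bounded convergence the same holds after averaging over $v=\sqrt\beta a\psi'$. By (d), the averaged operator, times a factor bounded in $\eps$, is within $o(1)$ of $\cA(\mu e^{-\beta a^2/2})$ in Hilbert--Schmidt norm as $j_1\to\infty$. Hence $\langle f,\cA(\mu e^{-\beta a^2/2})f'\rangle\to0$.

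Choose $b_1,\ldots,b_n\in\mathcal C_c^\infty((1,2);[0,1])$ with disjoint supports, each equal to $1$ on an interval. Put $\zeta_\tau=\mu(1-\sum_i\tau_ib_i^2)$. We have shown that $\langle f,\cA(\zeta_\tau)f'\rangle\to0$ for small $\tau_i\geqslant0$. By Vitali's theorem this holds on the polydisc $|\tau_i|\leqslant3$. On that polydisc let
\begin{equation}
\Pi(\tau)=\lim\,\langle f,\cA(\zeta_\tau)f\rangle\langle f',\cA(\zeta_\tau)f'\rangle.
\end{equation}
This function is holomorphic and bounded independently of $n$.

Suppose that $\tau$ is real and $\tau_i=1$. Then $\zeta_\tau$ vanishes on an interval, so $\cA(\zeta_\tau)=\cA_1e^{-tH^0}\cA_2$ with $t>0$ and $\cA_1,\cA_2$ preserving positivity. Cutting at multiples of $L^{-j_0}$ inside this interval, with $j_0$ enlarged, we see from (a) and (b) that $\cA_1$ and $\cA_2$ can both be taken bounded in $\eps$. As $e^{-tH^0}$ is compact and improves positivity, one of $\cA_1^*f$ and $\cA_2f'$ tends weakly to zero. In either case $\Pi(\tau)=0$.

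Thus $\Pi$ is divisible by $\prod_i(1-\tau_i)$, and the maximum principle gives $|\Pi(0)|\leqslant C2^{-n}$. For large $n$ this contradicts (\ref{split}).
\end{proof}

\subsection{Analyticity of the energy}

Assume that the interior of $I$ meets $(0,\frac12)$. Let $c_\eps$ be the Taylor polynomial in $\mu$ of degree $n(I)$ of $-\log\mathrm Z^\eps$ for $R=T=1$ and $w=0$.

\begin{prop}\label{analytic}
Near each point of $\mathrm{Int}(I)\times\R$, the functions $E^\eps_w(R)-Rc_\eps$ extend holomorphically to a fixed complex neighborhood in $(g,\mu)$ and converge there. For real $g<\frac12$, the polynomials $c_\eps$ converge too.
\end{prop}

\begin{proof}
By (a) and (c), $c_\eps+\mathcal E/RT$ is bounded. So $\mathrm Z_T=e^{RTc_\eps}\mathrm Z^\eps$ satisfies $|\mathrm Z_T|\leqslant e^{CT}$. For real $g<\frac12$, $\mathrm Z^\eps$ converges locally uniformly in $\mu\in\C$ \cite{Fro}, and so does $c_\eps$. By Vitali's theorem, $\mathrm Z_T$ converges on the whole complex neighborhood.

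Consider $\mathfrak D(z)=\exp(-\sum_{T\geqslant1}z^T\mathrm Z_T/T)$, the sum being over integers. Its $n$th Taylor coefficient is at most $C^n$. For real $(g,\mu)$ we have $\mathfrak D(z)=\det(1-ze^{Rc_\eps-H^\eps})$, so there the coefficient is at most $C^n/n!$. The two-constants theorem in each variable gives the bound $C^n(n!)^{-1/4}$ on a smaller complex neighborhood. Hence $\mathfrak D$ is entire in $z$ there and converges locally uniformly. At real points the limit has a zero, by the lower bound in (a), and its smallest zero is simple by Lemma \ref{simple}. Rouch\'e's theorem finishes the proof.
\end{proof}

\section{Perturbation theory on the light cone}\label{SecPert}

In this section $g<\frac12$, and we rescale to $R=2\pi$. ``Generic'' means outside a countable set. We write $q=e^{i\pi g}$, $\omega=e^{2\pi ip}$ and
\begin{equation}
\gamma_n(p)=\frac{\Gamma(2p+ng)}{\Gamma(2p+1-ng)},\qquad C_\kappa=\frac{\Gamma(\kappa)\Gamma(\frac12-\kappa)}{4\sqrt\pi},\qquad m=\frac{\pi\mu\,\Gamma(1-2g)}{C_g},\qquad \mathfrak a=\frac{\Gamma(\xi/2)}{2\sqrt\pi\,\Gamma(\rho)}.
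\end{equation}
By the duplication formula, (\ref{mass}) reads $M=2\mathfrak am^\rho$. The function $\varphi(t)=\pi^{-1}\arg(1-q^{-2}t)$ increases from $0$ to $1-2g$ on $(0,\infty)$. By Lemma \ref{massive}, the Bethe equations
\begin{equation}\label{Bethe}
\sum_{k\geqslant0}\varphi\Big(\frac{s_j}{s_k}\Big)-\sum_{k\geqslant0}\varphi\Big(\frac{m^2}{s_js_k}\Big)=j+\frac{1+w}2,\qquad j\geqslant0,
\end{equation}
have a unique positive solution with $\mathfrak as_j^\rho=j+O(\sqrt j)$. Our aim is the following identity.

\begin{prop}\label{pert}
For $0<g<\frac12$,
\begin{equation}\label{energy}
\lim_{\eps\to0}E^\eps_w(2\pi)=\frac{w^2}{8g}-\frac1{12}-2\sum_{j,k\geqslant0}\varphi\Big(\frac{m^2}{s_js_k}\Big).
\end{equation}
\end{prop}

Both sides are analytic in $(g,\mu)$, including at $\mu=0$. So it suffices to match each Taylor coefficient in $\mu$ for generic $g$ that are small depending on the order. All series in this section are formal.

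\subsection{Screening operators}

Let $\mathcal F=\bigoplus_{\nu\in\Z}\mathcal F_{p+\nu g}$ be a sum of chiral Fock spaces, with momentum $P=p+\nu g$ and energy $D=P^2/g+\mathsf N$. The vacuum $|p\rangle$ has energy $\Delta=p^2/g$. For $\sigma=\pm$, the vertex operator $V_\sigma(u)=e^{iuD}V_\sigma(0)e^{-iuD}$ shifts $P$ by $\sigma g$. For neutral products,
\begin{equation}\label{corr}
\langle p|V_{\sigma_1}(u_1)\cdots V_{\sigma_n}(u_n)|p\rangle=\prod_je^{2ip\sigma_ju_j}\prod_{j<k}\Big(2i\sin\frac{u_j-u_k-i0}2\Big)^{2g\sigma_j\sigma_k}.
\end{equation}
Moreover
\begin{equation}\label{exch}
V_\sigma(u)V_{\sigma'}(u')=q^{2\sigma\sigma'}V_{\sigma'}(u')V_\sigma(u)\quad(0<u-u'<2\pi),\qquad V_\sigma(u+2\pi)=q^{-2}e^{4\pi i\sigma P}V_\sigma(u).
\end{equation}
If the positive charges sit at $u_i$ and the negative ones at $u_i'$, Cauchy's determinant bounds the last product in (\ref{corr}) by the locally integrable function
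\begin{equation}\label{cauchy}
\sum_{\pi}\prod_i\big|2\sin\tfrac12(u_i-u'_{\pi(i)})\big|^{-2g}.
\end{equation}
So products of vertex operators can be integrated against bounded functions of compact support. Our operators act on the vectors obtained from $|p\rangle$ in this way.

For a word $\sigma_1\cdots\sigma_n$, let $x(\sigma_1\cdots\sigma_n)$ be the integral of $V_{\sigma_1}(u_1)\cdots V_{\sigma_n}(u_n)$ over $2\pi>u_1>\cdots>u_n>0$. By (\ref{exch}), $x$ is a representation of the $q$-shuffle algebra of words. Let $\cU$ be the subalgebra generated by the one-letter words $y_\pm$. We use three facts, valid when $q$ is not a root of unity. The algebra $\cU$ is presented by the $q$-Serre relations of $\widehat{\mathfrak{sl}}_2$ \cite{Ros}. Its graded dimensions are those of the algebra with the same presentation at $q=1$ \cite{Dam}. It contains every alternating word \cite{Ter}. We complete $\cU$ by degree and write $\cU_0$ for its neutral part.

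Let $f_+=\left(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right)$, $f_-=f_+^{\mathrm t}$ and $\tau=\mathrm{diag}(1,-1)$, with rows and columns labelled $+,-$. The matrix
\begin{equation}
\bL(\lambda)=\sum_{\text{words}}\lambda^n\,(\sigma_1\cdots\sigma_n)\,f_{\sigma_1}\cdots f_{\sigma_n}
\end{equation}
involves only alternating words. Its inverse is the anti-ordered exponential, and reordering with (\ref{exch}) gives
\begin{equation}\label{inverse}
(\bL(\lambda)^{-1})_{\pm\pm}=\bL_{\mp\mp}(q\lambda),\qquad(\bL(\lambda)^{-1})_{\pm\mp}=-q^{-1}\bL_{\pm\mp}(q\lambda).
\end{equation}
On $\mathcal F\otimes\cU$ define a one-parameter group and a transfer matrix by
\begin{equation}\label{UT}
U_a=e^{-iaD}\,\mathrm{Pexp}\int_0^a\sum_\sigma V_\sigma(u)y_\sigma\,\dd u,\qquad
\bT=\sum_{k,l=\pm}e^{2\pi ikP}x(\bL_{kl}(\lambda))\otimes\bL_{kl}\Big(\frac{1-q^2}\lambda\Big).
\end{equation}
Later times stand to the left. We regard $\bT$ as a Laurent series in $s$, where
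\begin{equation}
\lambda^2=q\,\mathfrak c\,s,\qquad \mathfrak c=\frac{C_g\sin\pi g}{\pi\Gamma(1-2g)}.
\end{equation}

\begin{lem}\label{commute}
$\bT$ commutes with $U_a$.
\end{lem}

\begin{proof}
Put $\cL=x(\bL(\lambda))$, $\Theta=\bL((1-q^2)/\lambda)^{\mathrm t}$, $\mathsf G=e^{2\pi iP\tau}$ and $F_\sigma=\lambda f_\sigma$, so that $\bT=\tr(\mathsf G\cL\Theta)$. Shuffling a letter into an alternating word (cf.\ \cite[Section 5]{Ter}) gives
\begin{equation}\label{star}
q^{-\sigma\tau}\Theta q^{\sigma\tau}F_\sigma-F_\sigma\Theta=q^{-\sigma\tau}y_\sigma\Theta q^{-\sigma\tau}-\Theta y_\sigma.
\end{equation}
By (\ref{exch}), $\cL$ commutes with $q^{-\sigma\tau}V_\sigma(0)$, and
\begin{equation}
V_\sigma(0)\mathsf G=\mathsf Gq^{-2\sigma\tau}V_\sigma(0),\qquad \mathsf GV_\sigma(2\pi)F_\sigma=q^{\sigma\tau}F_\sigma\mathsf Gq^{-\sigma\tau}V_\sigma(0).
\end{equation}
Translating the interval $[0,2\pi]$ produces two boundary terms:
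\begin{equation}
i[D,\bT]=\sum_\sigma\tr\big(\mathsf GV_\sigma(2\pi)F_\sigma\cL\Theta-\mathsf G\cL V_\sigma(0)F_\sigma\Theta\big).
\end{equation}
By the relations above this is $\sum_\sigma\tr(\mathsf G\cL V_\sigma(0)X_\sigma)$, where $X_\sigma$ is the left side of (\ref{star}). Similarly, $[\sum_\sigma V_\sigma(0)y_\sigma,\bT]$ is the same expression with the right side of (\ref{star}). The matrix elements of $U_{-a}\bT U_a$ are absolutely continuous in $a$ by Fubini's theorem, and we have shown that their derivative vanishes.
\end{proof}

\subsection{Effective operators}

\begin{lem}\label{eff}
For generic $p$ there are $\Omega\in\mathcal F\otimes\cU$ and $h\in\cU_0$ with $\langle p|\Omega=1$ and $U_a\Omega=\Omega e^{-iah}$. Suppose that $W$ is a $\cU$-module and that a series $\Psi\in\mathcal F\otimes W$ satisfies $U_a\Psi=\Psi e^{-iah'}$, where $h'=\Delta+\cdots$ commutes with the action of $\cU$. Then $\Psi=\Omega\,\langle p|\Psi$.
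\end{lem}

\begin{proof}
Suppose that the equation holds below degree $n$, and let $e^{-ia\Delta}c(a)$ be the error in degree $n$. The group law gives $c(a+b)=e^{-ia(D-\Delta)}c(b)+c(a)$. The vacuum component of $c$ is thus linear in $a$, and it defines $h_n$. On the complement we need $c(a)=(1-e^{-ia(D-\Delta)})\Omega_n$. Comparing $c(a+2\pi)$ with $c(2\pi+a)$, we see that this is solved by
\begin{equation}\label{recursion}
\Omega_n=\frac{c(2\pi)}{1-e^{-2\pi i(2\nu p+\nu^2g)}}\quad\text{on }\mathcal F_{p+\nu g},\ \nu\neq0,\qquad \Omega_n=\frac1{2\pi}\int_0^{2\pi}c(b)\,\dd b\quad\text{on }\mathcal F_p\ominus|p\rangle.
\end{equation}
For the last claim, the lowest term of $\Psi-\Omega\langle p|\Psi$ has no vacuum component and is annihilated by $D-\Delta$. So it vanishes.
\end{proof}

In particular $\bT\Omega=\Omega\,t(s)$, where the coefficients of $t(s)=\sum_{n\in\Z}t_ns^n=\langle p|\bT\Omega$ lie in $\cU_0$ and commute with $h$. Second-order perturbation theory and a Beta integral give
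\begin{equation}\label{h1}
h=\Delta+\Gamma(1-2g)\big(\gamma_1(p)\,y_-y_++\gamma_1(-p)\,y_+y_-\big)+\cdots.
\end{equation}

\subsection{Spin chains}

We evaluate $t$ and $h$ in explicit modules. Give the basis vectors $+,-$ of the $k$th factor of $(\C^2)^{\otimes N}$ the depths $d_k=0,1$, put $d=\sum_kd_k$, and let
\begin{equation}
y_\sigma=\sum_kY^k_\sigma,\qquad Y_\sigma^k=z_kf^{(k)}_\sigma q^{2\sigma(d_1+\cdots+d_{k-1})},\qquad z_k^2=q\,\mathfrak c\,\alpha_k.
\end{equation}
This is a tensor product of evaluation modules. An element $X\in\cU_0$ acts on the top vector, where $d=0$, by a scalar $\ev X$. The $R$-matrix permutes the factors \cite{CP}, so $\ev X$ is symmetric in the $\alpha_k$, and setting $\alpha_N=0$ removes a site. Therefore $\ev$ is a homomorphism into $\C[[b_1,b_2,\ldots]]$, where
\begin{equation}\label{bn}
b_n=\frac{q^n}{n(q^n+q^{-n})}\sum_k\alpha_k^n
\end{equation}
has weight $n$. For sequences $a,b$ put $Q(s)=\exp\sum_{n\geqslant1}(a_ns^n+b_ns^{-n})$ and
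\begin{equation}
\mathfrak M_p(a,b)=\frac{\omega\,Q(q^2s)+\omega^{-1}Q(q^{-2}s)}{Q(s)},\qquad \mathcal S(a,b)=\frac1\pi\sum_{n\geqslant1}n\sin(2\pi ng)\,a_nb_n.
\end{equation}
A term $s^i$ times a coefficient of weight $j$ is given the total degree $i+2j$. The linear part of $\mathfrak M_p$ is
\begin{equation}\label{linear}
\sum_n\big(\ell_n(p)a_ns^n+\ell_n(-p)b_ns^{-n}\big),\qquad \ell_n(p)=-4\sin(\pi ng)\sin(\pi(ng+2p)).
\end{equation}
By induction on the total degree, $\mathfrak M_p(a,b)$ determines $(a,b)$ for generic $p$.

\begin{prop}\label{top}
There are power series $A(b;p)=(A_n(b;p))_{n\geqslant1}$ with $A_1(0;p)=-C_g\gamma_1(p)$ such that
\begin{equation}
\ev t=\mathfrak M_p(A(b;p),b),\qquad \ev h=\Delta-\mathcal S(A(b;p),b).
\end{equation}
\end{prop}

\begin{proof}
We work on the subspace $P=p+gd$. Let $\Psi$ be $\Omega$ applied to the top vector, and let $\langle\circ|$ be the covector $\langle p|\otimes\langle\mathrm{top}|$. Put $X^k(u)=\sum_\sigma V_\sigma(u)Y^k_\sigma$. For $k<l$ and $0<u-u'<2\pi$, $X^k(u)$ commutes with $X^l(u')$. So for $0\leqslant a\leqslant2\pi$ the ordered exponential in $U_a$ factors over the sites, with site $1$ on the right.

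Define
\begin{equation}
\mathsf S=\omega^{-2d_1}q^{-2d_1d}\,\mathrm{Pexp}\int_0^{2\pi}X^1.
\end{equation}
Moving this ordered exponential through $U_a$ replaces $X^1(u)$ by $X^1(u+2\pi)$. By (\ref{exch}), conjugation with the prefactor then gives the operators $X^k$ of the chain ordered $(2,\ldots,N,1)$. Thus $\mathsf S$ intertwines the two chains. By Lemma \ref{eff} it maps $\Psi$ to $\kappa_1$ times the corresponding vector, where $\kappa_1=\langle\circ|\mathsf S\Psi$. The product of $N$ successive cyclic shifts is $e^{2\pi i\Delta}U_{2\pi}$, so
\begin{equation}\label{kappaprod}
e^{-2\pi i(\ev h-\Delta)}=\kappa_1\cdots\kappa_N.
\end{equation}
The series $\kappa_1$ is symmetric in $\alpha_2,\ldots,\alpha_N$, is stable in $N$, and equals $1$ at $\alpha_1=0$. We may therefore define $A$ by
\begin{equation}\label{kappa}
\kappa_k=Q^>(q^2\alpha_k)/Q^>(\alpha_k),\qquad Q^>(s)=\exp\sum_nA_n(b;p)s^n.
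\end{equation}
Now (\ref{bn}) and (\ref{kappaprod}) give the formula for $\ev h$. Comparison with (\ref{h1}) gives $A_1(0;p)$.

For $N=1$, the linear system (\ref{star}) determines $\bL((1-q^2)/\lambda)$ up to a scalar series in $\alpha/s$. The solution is
\begin{equation}\label{sixv}
\bL_{++}=\mathrm{diag}\Big(1-\frac{q^2\alpha}s,1-\frac\alpha s\Big),\quad \bL_{--}=\mathrm{diag}\Big(1-\frac\alpha s,1-\frac{q^2\alpha}s\Big),\quad \bL_{\mp\pm}=(1-q^2)\frac z\lambda f_\pm.
\end{equation}
For general $N$, $\bL$ is the product of the one-site matrices in the order $N,\ldots,1$. Let $\mathsf f(s)$ be the product of the omitted scalars, and put $\tilde\bT=\bT/\mathsf f$, $\mathsf a=\prod_k(1-q^2\alpha_k/s)$ and $\mathsf d=\prod_k(1-\alpha_k/s)$. Then $\ev\bL_{++}=\mathsf{fa}$ and $\ev\bL_{--}=\mathsf{fd}$. Applied to the top vector, (\ref{inverse}) gives $(\mathsf{fd})(s)\,(\mathsf{fa})(q^{-2}s)=1$. With (\ref{bn}) this means
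\begin{equation}\label{scalars}
\mathsf{fa}=\frac{Q^<(q^2s)}{Q^<(s)},\qquad \mathsf{fd}=\frac{Q^<(q^{-2}s)}{Q^<(s)},\qquad Q^<(s)=\exp\sum_nb_ns^{-n}.
\end{equation}

The top covector is annihilated by $\bL_{-+}$. Using this, (\ref{sixv}) and (\ref{inverse}), we find
\begin{equation}
\langle\circ|\tilde\bT(\alpha_1)=\omega\,\mathsf a(\alpha_1)\langle\circ|\mathsf S,\qquad \langle\circ|\tilde\bT(q^2\alpha_N)=\omega^{-1}\mathsf d(q^2\alpha_N)\langle\circ|\mathsf S'^{-1},
\end{equation}
where $\mathsf S'$ is the shift from $(N,1,\ldots,N-1)$ to $(1,\ldots,N)$. Apply these covectors to $\Psi$. By (\ref{kappa}) and symmetry, the power series
\begin{equation}
s^N\big(\mathsf f^{-1}(\ev t)\,Q^>(s)-\omega\,\mathsf a\,Q^>(q^2s)-\omega^{-1}\mathsf d\,Q^>(q^{-2}s)\big)
\end{equation}
vanishes at all $2N$ points $s=\alpha_k,q^2\alpha_k$. So its terms have degree at least $2N$ in $(s,\alpha)$. By (\ref{scalars}), the terms of $\ev t-\mathfrak M_p(A,b)$ have degree at least $N$. These series are stable in $N$, so the difference vanishes.
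\end{proof}

\begin{lem}\label{bounds}
Let $\mathsf c(p)$ be the coefficient of $b_{m_1}\cdots b_{m_k}$ in $A_n$, and let $l=n+\sum_im_i$. Then $\mathsf c$ is holomorphic for $\re p>-g/2$ and bounded for $\re p\geqslant0$. As $\im p\to-\infty$ it is $O(|\im p|^{-l(1-2g)})$, and $O$ can be replaced by $o$ if $k\geqslant1$.
\end{lem}

\begin{proof}
By (\ref{recursion}), $\Psi$ is meromorphic in $p$. In the lowest degree in which it has a pole at a given point, the leading Laurent coefficient has no vacuum component and is annihilated by $D-\Delta=2pd+gd^2+\mathsf N$. As $d\geqslant0$, this is impossible for $\re p>-g/2$.

Let $\Lambda=-\im p\geqslant1$. The denominators in (\ref{recursion}) are bounded below, since $\nu=d\geqslant1$. So the coefficients of $\kappa_1$ of degree $l$ in $\alpha$ are polynomials in integrals of (\ref{corr}) against bounded functions, with $l$ pairs of charges in all. The operators are time-ordered and the depth is never negative. Hence the $i$th negative charge $u'_i$ is later than the $i$th positive charge $u_i$, and the first product in (\ref{corr}) has modulus $\prod_ie^{-2\Lambda|u_i-u_i'|}$.

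The convolution of $e^{-2\Lambda|u|}$ with $|\sin(u/2)|^{-2g}$ is $O(\Lambda^{2g-1})$ in $\mathrm L^\infty$ and $O(\Lambda^{-1})$ in $\mathrm L^1$ over a period. So a cycle of length $r$ of the permutation in (\ref{cauchy}) contributes $O(\Lambda^{2g-r})$. This proves the $O$ bound. It also shows that, up to lower order, only configurations of tight pairs $(u_i,u_i')$ contribute, with the pairs separated modulo $2\pi$ from each other and from $0$. On such configurations (\ref{corr}) factorizes asymptotically between positive times, which belong to $\mathsf S$, and negative times, which belong to $\Psi$. Since $\langle\circ|\Psi=1$, to leading order $\kappa_1=\langle\circ|\mathsf S|\circ\rangle$. This depends only on $\alpha_1$, which proves the $o$ bound.

For $\im p\geqslant1$, boundedness follows from the same argument with time reversed, applied to $\kappa_1^{-1}$. In the strip $|\im p|\leqslant1$ the integrals are bounded and the denominators are periodic in $p$. So $\mathsf c$ is bounded on a periodic family of vertical segments, and the maximum principle applies.
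\end{proof}

\subsection{Reflection}

The next lemma shows that nothing was lost by evaluating on top vectors.

\begin{lem}\label{central}
For generic $g$ and then generic $p$, $\ev$ is an isomorphism from the centralizer of $h$ in $\cU_0$ onto $\C[[b]]$. The centralizer is topologically generated by the $t_{-n}$, $n\geqslant1$.
\end{lem}

\begin{proof}
By (\ref{h1}), injectivity follows if $X\mapsto([X,y_-y_++ry_+y_-],\ev X)$ is injective on each homogeneous part of $\cU_0$ for generic $(q,r)$. The graded dimensions do not jump at $q=1$. So in suitable monomial bases this map has a matrix which is rational in $(q,r)$ and regular at $(1,-1)$, and it suffices to treat that point.

There $\cU$ is the enveloping algebra of the Lie algebra spanned by $z^{2k+1}f_\pm$ and $z^{2k+2}\tau$, $k\geqslant0$, and the commutator is with $z^2\tau$. Identify $\cU$ with the symmetric algebra by symmetrization. On the component with $i$ factors $f_-$ and $j$ factors $f_+$, the operator $\mathrm{ad}(z^2\tau)$ is multiplication by $2(z_1^2+\cdots+z_i^2-z_1'^2-\cdots-z_j'^2)$. Its kernel therefore consists of the polynomials in the $z^{2k}\tau$. These generators evaluate to the power sums, which are algebraically independent.

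By Proposition \ref{top} and (\ref{linear}), the $\ev t_{-n}$ are formal coordinates on $\C[[b]]$. This gives the remaining claims.
\end{proof}

So Proposition \ref{top} holds for $t$ and $h$ themselves, with $b_n$ replaced by elements of the centralizer. Both operators in (\ref{UT}) are invariant under charge conjugation, which sends $p$ to $-p$. Hence there is a formal change of variables $b\mapsto b'$ with
\begin{equation}\label{reflect}
\mathfrak M_p(A(b;p),b)=\mathfrak M_{-p}(A(b';-p),b').
\end{equation}
At this point refer to Appendices \ref{AppLin} and \ref{AppOsc}, where a second solution $A^{\mathrm{osc}}$ of (\ref{reflect}) is constructed.

\begin{prop}\label{identify}
Given $N_0$, for generic $g<1/(2N_0)$ the series $\sum_nA_ns^n$ and $\sum_nA_n^{\mathrm{osc}}s^n$ agree up to total degree $N_0$.
\end{prop}

\begin{proof}
Otherwise, take the lowest total degree at which they differ. In that degree take a monomial $s^{m_0}b_{m_1}\cdots b_{m_k}$ of the difference with $k$ minimal, and let $\mathsf c(p)$ be its coefficient. The values of $A_1(0;p)$ agree, so $l=\sum_{i=0}^km_i\geqslant2$.

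By (\ref{linear}), $b'_n=b_n\ell_n(-p)/\ell_n(p)$ up to products and terms of higher weight. Subtracting the two versions of (\ref{reflect}) thus gives, near the imaginary axis,
\begin{equation}
\mathsf c(p)\prod_{i=0}^k\sin(\pi(m_ig+2p))=\mathsf c(-p)\prod_{i=0}^k\sin(\pi(m_ig-2p)).
\end{equation}
The function $\gamma_m(p)\sin(\pi(mg+2p))$ is even, and $1/\gamma_m$ is holomorphic for $\re p\geqslant0$. So $\mathsf c/\prod_i\gamma_{m_i}$ extends to an even entire function. By Lemmas \ref{bounds} and \ref{osc}, it has order at most $1$ and is polynomially bounded on the two diagonals. By Phragm\'en--Lindel\"of it is a polynomial. Since $|\prod_i\gamma_{m_i}|\asymp|p|^{2lg-k-1}$ and $k+1\leqslant l$, the same lemmas show that it tends to zero along $\arg p=-\pi/4$. Hence $\mathsf c=0$.
\end{proof}

\subsection{Gluing the two chiralities}

\begin{proof}[Proof of Proposition \ref{pert}]
Take a second copy $\bar{\mathcal F}$ with $\bar p=p-w/2$, and restrict to $P-\bar P=w/2$. At $p=w/4$ this is the Hilbert space of the model. In real time, the interaction density becomes $-\mu\sum_\sigma V_\sigma(u)\bar V_\sigma(v)$ as $\eps\to0$, with $u=t+x$ and $v=t-x$.

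Apply the proof of Lemma \ref{eff} to the Dyson series, with $D+\bar D$ in place of $D$. It gives an eigenvector, unique up to a scalar, with eigenvalue $\Delta+\bar\Delta+\delta E$. The coefficients of $\delta E$ are polynomials in integrals of correlation functions. They are continuous at $p=w/4$, because $g$ is irrational. The same recursion computes the Taylor coefficients of $E^\eps_w$ from the mollified correlation functions. These converge almost everywhere, and for small $g$ they are uniformly integrable by the inequalities of H\"older and Jensen. So at $p=w/4$, the series $w^2/8g-1/12+\delta E$ is the Taylor series of the left side of (\ref{energy}).

We now change the Cauchy surface. By (\ref{exch}), the interaction density commutes at spacelike separation. Hence the time-ordered exponentials over the regions between achronal curves compose, and the interacting translation groups attached to different curves are conjugate. Choose the curve
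\begin{equation}
\{u=0,\ 0\leqslant v\leqslant2\pi\}\cup\{v=0,\ 0\leqslant u\leqslant2\pi\}.
\end{equation}
Translating it by $a\leqslant2\pi$ in $u$ sweeps out $[0,a]\times[0,2\pi]$. There time ordering agrees with ordering in $u$, and $\dd t\,\dd x=\frac12\dd u\,\dd v$. So this translation is $U_a$ in the module $y_\sigma\mapsto\frac{i\mu}2\bar x(y_\sigma)$. In that module,
\begin{equation}
\bT=\sum_{k,l}e^{2\pi ikP}x(\bL_{kl}(\lambda))\otimes\bar x(\bL_{kl}(\bar\lambda)),\qquad \lambda\bar\lambda=\mu q\sin\pi g,\quad\text{that is,}\quad s\bar s=m^2.
\end{equation}
Exchanging the two chiralities only multiplies this operator by $(-1)^w$. By Lemma \ref{commute}, it therefore commutes with translations in both $u$ and $v$. Our eigenvector is then an eigenvector of $\bT$ and of $U_a$. The momentum is not perturbed, so its eigenvalue for $U_a$ is $e^{-ia(\Delta+\delta E/2)}$.

Let $p$ be generic. By Lemmas \ref{eff} and \ref{central}, the eigenvector defines a character of the centralizer of $h$. So the eigenvalue of $\bT$ is $\mathfrak M_p(a,b)(s)$, with $a=A(b;p)$ and $\delta E=-2\mathcal S(a,b)$. Exchanging the chiralities and conjugating charges, the same eigenvalue is $(-1)^w\mathfrak M_{-\bar p}(\bar a,\bar b)(m^2/s)$, with $\bar a=A(\bar b;-\bar p)$. As $\mathfrak M_p$ determines its arguments, $b_n=m^{2n}\bar a_n$ and $\bar b_n=m^{2n}a_n$.

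These equations determine $a$ and $\bar a$ recursively in $m^2$. Let $p\to w/4$, so that $-\bar p\to w/4$ too. We obtain
\begin{equation}\label{fixed}
a=A(b;w/4),\qquad b_n=m^{2n}a_n,\qquad \delta E=-2\mathcal S(a,b).
\end{equation}
On the other hand, put $a_n=-\frac1n\sum_js_j^{-n}$ for the solution of (\ref{Bethe}) with small $m$. Then (\ref{Bethe}) is (\ref{chiral}) with $p=w/4$ and $b_n=m^{2n}a_n$, and the double sum in (\ref{energy}) is $\mathcal S(a,b)$. By Lemma \ref{osc} and Proposition \ref{identify}, this $a$ satisfies (\ref{fixed}) to any given order when $g$ is small and generic.
\end{proof}

\section{Remaining steps}\label{SecRem}

\begin{lem}\label{contraction}
Let $I\subset(0,1)$ be compact, let $\eta$ be small, and let $C_1$ and then $r$ be large. For $g\in I$ and $MR\geqslant r(1+w)$, the system (\ref{DdV}) has a unique solution for which $Y=Z-MR\sinh\theta$ is holomorphic and bounded by $C_1(1+w)$ in $|\im\theta|<2\eta$. At fixed $M$, the energy $F_w(R)$ is real-analytic in $g$.
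\end{lem}

\begin{proof}
Write the imaginary parts as differences of integrals over $\R\pm i\eta$, with $e^{-iZ}$ on the lower contour. Then everything is holomorphic in $Y$ and in complex $g$ near $I$. The functions $G$ and $\vartheta$ are bounded in $|\im\theta|\leqslant4\eta$.

For $Y$ in the stated ball, the equations for the $\theta_h$ have unique solutions near $0$, with Lipschitz constant $C/MR$ in $Y$. On the contours, $\mathfrak L$ and its derivative in $Y$ are $O(e^{-cMR\cosh\re\theta})$. So (\ref{DdV}) maps the ball into itself, with Lipschitz constant $C(w/MR+e^{-cMR})<\frac12$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $I$ with the given value of $g$ and the point $\frac14$ in its interior. Proposition \ref{analytic} gives the limits $E_w(R)$ and their analyticity. For $g<\frac12$, Proposition \ref{pert}, Lemma \ref{massive} and scaling give
\begin{equation}\label{final}
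\frac{E_w(R)-F_w(R)}R=-\frac{M^2}4\tan\frac{\pi\xi}2-\lim_{\eps\to0}c_\eps(\mu)
\end{equation}
whenever $MR\geqslant r(1+w)$.

Now vary $g$ in $I$, choosing $\mu$ so that $M$ stays fixed. The left side of (\ref{final}) is analytic in $g$. It is independent of $(R,w)$ for $g<\frac12$, and hence for all $g$. Call it $e(\mu)$.

Finally, fix $n(I)+2$ positive values of $\mu$, and take the divided difference of $e(\mu)+\frac14M^2\tan\frac{\pi\xi}2$ at these points. It is meromorphic in $g$, with poles only at odd $\xi$, and it vanishes for $g<\frac12$. So it vanishes identically.
\end{proof}

\appendix

\section{Renormalization group flow}\label{AppRG}

We prove Proposition \ref{UV}. Put $r_j=L^{-j}$ and $\delta=2-2\re g$. The effective coupling at scale $r_j$ is of order $L^{-\delta j}$, so we can afford to lose a constant factor at every step. This allows simpler norms than in \cite{Pel}. Until the final integration, $C$ is independent of $L$ and $C_L$ need not be.

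\subsection{Scale decomposition}

By the Feynman--Kac formula, up to a factor depending only on $R$ and $T$,
\begin{equation}\label{FK}
\mathrm Z^\eps=\beta^{-1/2}\sum_{w'\in\Z}e^{-\Vert\nabla\ell\Vert_2^2/2\beta}\;\E\exp\Big(2n_\eps^g\int\zeta\cos\big(\Phi_0+\ell+\sqrt\beta\,\varrho_\eps*\psi\big)\Big).
\end{equation}
Here $\Phi_0$ is a uniform constant, $\ell$ is the linear function with windings $(w,w')$, and $\psi$ is the mean-zero free field on the torus.

Take a radial $F\in\mathcal C_c^\infty(\{|x|<\frac18\})$ with $\int_0^\infty\hat F(t)^2t\,\dd t=1$, and put $F_t=t^{-1}F(\cdot/t)$. Modulo constants, $\psi=\int_0^\infty t^{-1/2}F_t*\dd W_t$ for a cylindrical Brownian motion $W$. Let $J$ be maximal with $r_J\geqslant8\eps$. For $j_0\leqslant j<J$, let $\psi_j$ be the mollified contribution of $r_{j+1}<t<r_j$, and let $\psi_J$ be that of $t<r_J$. The covariance $\Gamma_j$ of $\psi_j$ has range at most $r_j/2$, and for $j<J$,
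\begin{equation}\label{cov}
\Gamma_j(x,x)=\frac{\log L}{2\pi}+O(1),\qquad |\nabla^k\Gamma_j|\leqslant C_kr_{j+1}^{-k}\quad(k\geqslant1),\qquad \sum_{i\geqslant j}\Gamma_i(x,x)=\frac{\log(r_j/\eps)}{2\pi}+O(1).
\end{equation}

A $j$-block is a closed square of the grid $r_j\Z^2$. A $j$-polymer $X$ is a union of $|X|$ such blocks. It is small if it is connected and $|X|\leqslant4$. For a $(j+1)$-polymer $X$, let $\bar X$ be the smallest $j$-polymer containing it. We use the standard fact that there is $\eta_0>0$ such that $|\bar X|\leqslant|X|/(1+\eta_0)$ for every connected $X$ which is not small, once $L$ is large \cite{Bry}.

\subsection{Complex \texorpdfstring{$\beta$}{beta}}

All our functionals are superpositions of exponentials $e^{i\langle n,\phi\rangle}$ of integer charge configurations $n$, with weights decaying faster than exponentially in the number of charges. On these, integration over $\sqrt\beta\psi_j$ is the operator $\E_j$ which multiplies by $e^{-\beta\langle n,\Gamma_jn\rangle/2}$.

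\begin{lem}\label{complex}
Let $|\arg\beta|$ be small depending on $L$, let $j<J$, and let $K$ depend on the field in a $(j+1)$-polymer $X$. Then, with the supremum over complex $v$,
\begin{equation}
|\E_jK(\phi)|\leqslant2^{|X|}\Big\Vert\sup_{|v|+r_j|\nabla v|\leqslant1}\big|K(\phi+|\beta|^{1/2}\psi_j+v)\big|\Big\Vert_{\mathrm L^2}.
\end{equation}
\end{lem}

\begin{proof}
For each $j$-block $B$, expand the white noise on $B\times(r_{j+1},r_j)$ in Legendre polynomials. This gives $\psi_j=\sum_{B,k}t_{B,k}u_{B,k}$ with independent standard Gaussians $t_{B,k}$. The function $u_{B,k}$ is supported within $r_j/4$ of $B$, and $|u_{B,k}|+r_j|\nabla u_{B,k}|\leqslant C_Lk^{-3}$.

Let $\alpha=\arg\sqrt\beta$. Each mode has to be integrated along $e^{i\alpha}\R$. We follow this line for $|t|\leqslant k|\alpha|^{-1/2}$ and continue horizontally beyond. The new contour stays within $k|\alpha|^{1/2}$ of the point $t$, so the field is displaced by an admissible $v$. The density with respect to the standard Gaussian is $1$ on the central part and has modulus at most $e^{t^2/6}$ elsewhere. Its squared $\mathrm L^2$ norm is thus at most $1+Ce^{-k^2/6|\alpha|}$. At most $9|X|$ blocks $B$ matter, and Cauchy--Schwarz concludes.
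\end{proof}

\subsection{One step}

An activity is a functional $K(X,\phi)$ of the $\C/2\pi\Z$-valued field on $X$ which is even in $\phi$ and multiplicative over the components of $X$. Put $\Vert\phi\Vert_{B}=r_j\sup_B|\nabla\phi|$ for a $j$-block $B$, and
\begin{equation}
\mathcal G_j(X,\phi)=\Big(1+\max_{B\subset X}\Vert\phi\Vert_B^2\Big)\exp\Big(4^{-j}\sum_{B\subset X}\Vert\phi\Vert_B^2\Big),\qquad
\Vert K\Vert_j=\sup_{X\text{ connected}}\ \sup_{|\im\phi|\leqslant\mathfrak hj}\frac{\mathsf A^{|X|}|K(X,\phi)|}{\mathcal G_j(X,\phi)}.
\end{equation}
We choose $\mathfrak h$, $L$, $\mathsf A$, $j_0$ large in this order.

Given $K$ at scale $j+1$, let $k^{(\nu)}$ be its part of total charge $\nu$. For small $S$ put $\mathsf Q(S)=\E_jk^{(0)}(S,0)$. Define
\begin{equation}\label{step}
K'(X')=\sum_{X,\mathcal Y}\E_jK(X)\prod_{S\in\mathcal Y}(-\mathsf Q(S)),
\end{equation}
the sum being over polymers $X$ and sets $\mathcal Y$ of small polymers with $\overline{X\cup\bigcup\mathcal Y}=X'$. By the finite range property, $K'$ is an activity at scale $j$, and
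\begin{equation}
\sum_{X'}K'(X')=\prod_S(1-\mathsf Q(S))\;\E_j\sum_XK(X).
\end{equation}

\begin{lem}\label{onestep}
Let $\mathsf L$ be the linear part of (\ref{step}). If $j\geqslant j_0$ and $C_L4^j\Vert K\Vert_{j+1}\leqslant1$, then
\begin{equation}
\Vert\mathsf LK\Vert_j\leqslant CL^\delta\Vert K\Vert_{j+1},\qquad \Vert K'-\mathsf LK\Vert_j\leqslant\big(C_L4^j\Vert K\Vert_{j+1}\big)^2.
\end{equation}
\end{lem}

\begin{proof}
For $(j+1)$-blocks, the variables $\Vert\psi_j\Vert_B$ have Gaussian tails uniformly in $L$, and they split into $C_L$ independent families. Also $\sum_{B\subset B'}\Vert\phi\Vert_B^2\leqslant\Vert\phi\Vert_{B'}^2$ for a $j$-block $B'$. Let $u=\max_{B\subset X}\Vert\phi\Vert_B$, and let $\mathsf e$ be the exponential factor in $\mathcal G_j(\bar X,\phi)$. For connected $X$, Lemma \ref{complex} gives
\begin{equation}\label{crude}
|\E_jK(X,\phi)|\leqslant(C/\mathsf A)^{|X|}\Vert K\Vert(1+u^2)\,\mathsf e.
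\end{equation}
If $X$ has $n$ components, absorb their polynomial factors using $1+x\leqslant\kappa^{-1}e^{\kappa x}$ with $\kappa=4^{-j-1}$. This gives the bound $(C/\mathsf A)^{|X|}(4^{j+1}\Vert K\Vert)^n\mathsf e$.

For $\mathsf A$ large, the geometric fact above shows that $\sum_Y(e\mathsf A)^{|\bar Y|}(C/\mathsf A)^{|Y|}$ over connected $Y$ meeting a given $j$-block is at most $C_L$. The part from polymers which are not small is at most $1$, which bounds their contribution to $\mathsf L$. The nonlinear terms involve $n\geqslant2$ connected polymers whose closures cover $X'$. They contribute at most
\begin{equation}
e^{-|X'|}\sum_{n\geqslant2}\frac1{n!}\big(C_L4^j|X'|\Vert K\Vert\big)^n\leqslant\big(C_L4^j\Vert K\Vert\big)^2.
\end{equation}

There remain at most $CL^2$ small polymers $X$ with $\bar X=X'$. Fix $x_0\in X$. For $\nu>0$, checking on exponentials gives
\begin{equation}
\E_jk^{(\nu)}(\phi)=e^{-(\nu-\frac12)\beta\Gamma_j(x_0,x_0)}\,\E\Big[e^{-i\sqrt\beta\psi_j(x_0)}k^{(\nu)}\Big(\phi+\sqrt\beta\psi_j+i\beta\big(\Gamma_j(\cdot,x_0)-\Gamma_j(x_0,x_0)\big)\Big)\Big],
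\end{equation}
and similarly for $\nu<0$. By (\ref{cov}), the shift is $O(1)$ on $X$, so it fits in the margin $\mathfrak h$. Shifting the zero mode by $\pm i$ gains $e^{-|\nu|}$. The charged terms thus sum to at most $CL^{-2\re g}$ times the right side of (\ref{crude}).

For the neutral term, $f(z)=\E_jk^{(0)}(X,z(\phi-\phi(x_0)))$ is even and entire, and we need $f(1)-f(0)$. If $u$ is small, use Cauchy's estimate on $|z|\leqslant c/u$. Otherwise use (\ref{crude}). In both cases $|f(1)-f(0)|\leqslant C\mathsf A^{-|X|}\Vert K\Vert u^2\mathsf e$, and $u^2\mathsf e\leqslant L^{-2}\mathcal G_j(\bar X,\phi)$.
\end{proof}

\subsection{Proof of Proposition \ref{UV}}

Let $V(B)$ be the interaction in the $J$-block $B$, and start from $K_J(X)=\E_J\prod_{B\subset X}(e^{V(B)}-1)$. Let $K_j^{(1)}$ be the part of $K_j$ linear in $\zeta$. It is the Wick-ordered cosine on single blocks, so by (\ref{cov}) its norm is at most $C_L\Vert\zeta\Vert_\infty e^{\mathfrak hj}L^{-\delta j}$. The multipliers of $\E_J$ have modulus at most $1$, so $\Vert K_J-K_J^{(1)}\Vert_J$ is bounded by $C_L$ times the square of this quantity. Since $K^{(1)}_j=\mathsf LK^{(1)}_{j+1}$, Lemma \ref{onestep} propagates
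\begin{equation}\label{induct}
\Vert K_j-K_j^{(1)}\Vert_j\leqslant L^{-3\delta j/2}
\end{equation}
as long as $j\geqslant j_0$ and $\Vert\zeta\Vert_\infty\leqslant L^{\delta j/8}$. It equally propagates the weaker bound $L^{-4\delta j/3}$.

Put $\mathcal E=-\sum_j\sum_S\log(1-\mathsf Q_j(S))$. Then (b) is clear. Step $j$ contributes $O(L^{2j})$ to $\mathcal E/RT$ on the disc $|\mu|\leqslant L^{\delta j/8}$. So Cauchy's estimate gives (c) with any $n(I)\geqslant17/\delta$.

For (a), $\Zr$ is the integral of $\sum_XK_{j_0}(X,\phi)$ over the remaining field $\phi$, summed as in (\ref{FK}). The integrand is at most $e^{CT}\exp(2\cdot4^{-j_0}\sum_B\Vert\phi\Vert_B^2)$. Split the remaining Gaussian field smoothly into frequencies below $2$ and above $1$. The first part has $O(T)$ modes. We integrate these along the real axis against their complex Gaussian densities, at a cost $e^{CT}$. The second part is white noise convolved with a Schwartz function, and the proof of Lemma \ref{complex} applies to it at a cost $e^{CT}$. By Sobolev's inequality, $\sum_B\Vert\phi\Vert_B^2$ is then bounded by a quadratic form whose operator norm relative to the covariance is bounded independently of $j_0$, and whose trace is $O(T)$. As $4^{-j_0}$ is small, the Gaussian integral and the sum over $w'$ are at most $e^{CT}$.

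For real parameters the integrand is positive. On the event $\max_B\Vert\phi\Vert_B\leqslant1$, which has probability bounded below, it is bounded below by the convergent cluster expansion \cite{KP}. This is the argument of \cite[Section 3]{Pel}. For constant real $\zeta$, all Coulomb gas integrands are positive when there is no shift and no winding. Real shifts only multiply them by phases, which gives the last claim of (a).

For (d), let $\psi'$ be $F_t*(\text{white noise})$ with $t=r_{j_1+1}$, normalized so that $\varrho_\eps*\psi'$ has variance $1$. Add $a\,\varrho_\eps*\psi'$ to $\psi_{j_1}$. The estimates above are unaffected, and so are the steps with $j>j_1$. At scale $j_1$, the new flow and the flow for $\zeta e^{-\beta a^2/2}$ have the same linear part, and both satisfy (\ref{induct}). Interpolate linearly between them with a complex parameter. The weaker inductive bound holds on a disc of radius $cL^{\delta j_1/6}$, so $\Zr$ is bounded there. By Schwarz's lemma, the two values differ by $O(L^{-\delta j_1/6})$.\qed

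\section{Bethe equations}\label{AppBethe}

Throughout, $g<\frac12$. Put $\mathsf K(\theta)=\frac{\dd}{\dd\theta}\varphi(e^{\theta/\rho})$. This kernel is even and positive, and it decays like $e^{-|\theta|/\rho}$ with $1/\rho>1$. Its Fourier transform satisfies
\begin{equation}\label{Khat}
\hat{\mathsf K}(k)=\frac{\sinh(\pi(1-\xi)k/2)}{\sinh(\pi(1+\xi)k/2)},\qquad \hat G=-\frac{\hat{\mathsf K}}{1-\hat{\mathsf K}},\qquad \int\mathsf Ke^\theta=1,\qquad \mathfrak d:=\int\mathsf K\,\theta\sinh\theta=\pi\tan\frac{\pi\xi}2.
\end{equation}

\subsection{Linearization}\label{AppLin}

Along with (\ref{Bethe}) we consider
\begin{equation}\label{chiral}
\sum_{k\geqslant0}\varphi\Big(\frac{s_j}{s_k}\Big)+\frac1\pi\sum_{n\geqslant1}b_n\sin(2\pi ng)\,s_j^{-n}=j+\frac12+2p,\qquad j\geqslant0.
\end{equation}
The unknowns $\mathfrak as_j^\rho-j$ lie in the Banach space $\mathcal B$ of sequences which are $O(\sqrt{j+1})$. The parameter $b$ is measured by the supremum of $\sum b_ns^{-n}$ outside a disc containing no $s_j$.

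\begin{lem}\label{IFT}
Equation (\ref{Bethe}) with $m\geqslant0$, and equation (\ref{chiral}) with $b=0$, have at most one positive solution. Such a solution extends, locally uniquely, to a holomorphic function of $(g,m^2)$ or of $b$ respectively.
\end{lem}

\begin{proof}
For two solutions, $\log(s_j'/s_j)$ tends to zero. At an index where its modulus is maximal and nonzero, the left sides of the equation differ, because $\varphi$ is increasing. This proves uniqueness.

Comparison with an integral and (\ref{Khat}) give $\sum_k\varphi(((j+1)/(k+1))^{1/\rho})=j+O(1)$, also for complex $g$ near the real axis. So the equations define a holomorphic map from an open subset of $\mathcal B$ to $\mathcal B$. In the variables $x_j=\delta\log s_j$, its derivative has the form
\begin{equation}
\sum_k\kappa_{jk}(x_j-x_k)+\sum_k\bar\kappa_{jk}(x_j+x_k),\qquad \kappa_{jk}>0,\quad\bar\kappa_{jk}\geqslant0.
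\end{equation}
This is injective by the maximum principle. The row sums of $\kappa+\bar\kappa$ are comparable to $j+1$. Dividing by them gives an operator $1-\mathsf P$ on sequences which are $O(u_j)$, where $u_j=(j+1)^{-1/2}$. We have $(|\mathsf P|u)_j/u_j\to\int\mathsf Ke^{\theta/2}<1$. So $\mathsf P$ is a strict contraction up to finite rank, and $1-\mathsf P$ is invertible. The implicit function theorem applies.
\end{proof}

\subsection{An anharmonic oscillator}\label{AppOsc}

\begin{lem}\label{osc}
For $p\geqslant0$, equation (\ref{chiral}) has a positive solution at $b=0$. Given $N_0$ and an irrational $g<1/(2N_0)$, there are series $A^{\mathrm{osc}}_n(b;p)$, defined up to weight $N_0$, with the following properties.
\begin{enumerate}
\item[(a)] They satisfy (\ref{reflect}) for $|\re p|<g/2$, and $A^{\mathrm{osc}}_1(0;p)=-C_g\gamma_1(p)$.
\item[(b)] The coefficient of $b_{m_1}\cdots b_{m_k}$ in $A_n^{\mathrm{osc}}$ is holomorphic for $\re p>-g/2$ and has order at most $1$ for $\re p\geqslant0$. On $\arg p=\pm\pi/4$ it is $O(|p|^{1-k-(2-2g)l})$, where $l=n+\sum_im_i$.
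\item[(c)] For $p\geqslant0$, $A_n^{\mathrm{osc}}$ is the Taylor series in $b$ of $-\frac1n\sum_js_j^{-n}$ for the solution of (\ref{chiral}).
\end{enumerate}
\end{lem}

\begin{proof}
Put $\kappa_0=g$ and $\kappa_n=1-ng$, and consider
\begin{equation}\label{ode}
\psi''(y)=\Big(4p^2+e^{2y}+\sum_{n=0}^{N_0}\epsilon_ne^{2\kappa_ny}\Big)\psi(y),\qquad \epsilon_0=-s,\quad\epsilon_n=c_ns^{-n}\ \ (n\geqslant1).
\end{equation}
For $\re p>-g/2$, Volterra iteration gives a solution $\psi_p\sim e^{2py}$ at $-\infty$. The Liouville--Green theorem \cite[Chapter 6]{Olv} gives a solution
\begin{equation}
\psi_\infty\sim e^{-y/2}\exp\Big(-\int e^y\Big(1+\sum_{n\geqslant1}\epsilon_ne^{-2ngy}\Big)^{1/2}\dd y\Big),\qquad \re y\to+\infty,\quad|\im y|\leqslant\pi,
\end{equation}
where the square root is expanded and integrated term by term. Let $Q$ be their Wronskian, divided by its value at $\epsilon=0$. It is entire in $\epsilon$.

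Using these two approximations at the ends and Gronwall's inequality in between gives
\begin{equation}\label{order}
\log|Q|\leqslant C(1+|p|+|s|^\rho)\log(2+|p|+|s|)
\end{equation}
for $\re p\geqslant0$ and bounded $\epsilon_1,\ldots,\epsilon_{N_0}$. If $\arg p=\pm\pi/4$ and $|\epsilon_n|\leqslant c|p|^{2-2\kappa_n}$, the potential is a small relative perturbation of $4p^2+e^{2y}$. Then the Liouville--Green approximation holds on all of $\R$ with error $O(1/|p|)$, so $Q\neq0$ and $|\log Q|\leqslant C|p|$. At $\epsilon=0$ the solutions are Bessel functions, and
\begin{equation}\label{bessel}
\partial_{\epsilon_n}\log Q=\mathrm{f.p.}\int e^{2\kappa_ny}(I_{2p}K_{2p})(e^y)\,\dd y=C_{\kappa_n}\frac{\Gamma(2p+\kappa_n)}{\Gamma(2p+1-\kappa_n)}.
\end{equation}

Expand $\log Q=a_0+\sum_n(a_ns^n+b_ns^{-n})$, giving $c_n$ weight $n$. By (\ref{bessel}), $b_n=C_{\kappa_n}c_n/\gamma_n(p)$ up to products and terms of higher weight. So up to weight $N_0$ we can solve for $c$ and write $a=A^{\mathrm{osc}}(b;p)$. The first two claims of (b) follow from (\ref{order}). For the third, rescale $s$ by $|p|^{2-2g}$ and $c_n$ by $|p|^{2n}$. By Cauchy's estimate, the coefficients of $|p|^{-1}\log Q$ are then bounded, and the coefficient of $c_ns^{-n}$ is bounded below. Undoing the scaling gives the claim.

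Equation (\ref{ode}) is invariant under $(y,s)\mapsto(y+i\pi,q^{-2}s)$, and this substitution multiplies $\psi_p$ by $\omega$. The growing terms of $\psi_\infty(y\pm i\pi,q^{\mp2}s)$ are opposite. So the sum of these two solutions is $t(s)\psi_\infty$, with $t$ even in $p$. Taking Wronskians,
\begin{equation}\label{TQ}
t(s)Q(s)=\omega\,Q(q^2s)+\omega^{-1}Q(q^{-2}s).
\end{equation}
This and (\ref{bessel}) prove (a).

Now let $p\geqslant0$, and first let $c=0$, in which case any $g<\frac12$ is allowed. The zeros $s_j$ of $Q$ are the simple positive eigenvalues of a Sturm--Liouville problem, and $Q=\prod_j(1-s/s_j)$ by (\ref{order}). Dirichlet--Neumann bracketing gives $\mathfrak as_j^\rho=j+O(\sqrt j)$. By (\ref{TQ}), the numbers $\sum_k\varphi(s_j/s_k)-\frac12-2p$ form a strictly increasing sequence of integers. For $p>0$ we have the Bohr--Sommerfeld asymptotics $\mathfrak as_j^\rho=j+\frac12+p/g+o(1)$ \cite[Lecture IV]{DM}. By comparison with an integral, the $j$th integer then equals $j$ for large $j$. For $p<\frac14$ the first integer is nonnegative, so the $j$th equals $j$ for all $j$. Continuity in $p$ proves (\ref{chiral}) at $b=0$ for all $p\geqslant0$.

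Finally let $c$ be small and real, and consider zeros with $|s|\geqslant s_0/2$. Write
\begin{equation}
\mathsf a=\int|\psi'|^2+(4p^2+e^{2y})|\psi|^2,\qquad \mathsf b_n=\int e^{2\kappa_ny}|\psi|^2\leqslant C\mathsf a.
\end{equation}
At a zero, $s\,\mathsf b_0=\mathsf a+\sum_{n\geqslant1}c_ns^{-n}\mathsf b_n$. Hence $|s|\mathsf b_0\asymp\mathsf a$. The imaginary part gives $|\im s|\leqslant C|c||\im s|$, so $s$ is real, and then positive. The $j$th eigenvalue of the right side relative to $\mathsf b_0$ is $s_j(0)(1+O(|c|/s))$, and its logarithm has Lipschitz constant $O(|c|/s^2)$ in $s$. So there is exactly one zero $s_j(c)=s_j(0)+O(|c|)$ for each $j$, and it is simple by continuity in $c$.

By Hadamard's theorem, $Q$ is a constant times $\exp(\sum_nb_ns^{-n})\prod_j(1-s/s_j(c))$ in this region. By (\ref{TQ}) and continuity, the $s_j(c)$ solve (\ref{chiral}). Lemma \ref{IFT} now gives (c).
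\end{proof}

\subsection{The integral equation}

\begin{lem}\label{massive}
For every $m\geqslant0$, equation (\ref{Bethe}) has a unique positive solution with $\mathfrak as_j^\rho-j\in\mathcal B$. It is analytic in $(g,m^2)$. For $m>0$ it yields a solution of (\ref{DdV}) with $R=2\pi$ and $|Z-MR\sinh\theta|\leqslant C(1+w)$ near $\R$. The right side of (\ref{energy}) equals $F_w(2\pi)-\frac\pi2M^2\tan\frac{\pi\xi}2$, with $F_w$ computed from this solution.
\end{lem}

\begin{proof}
Consider a solution with $m>0$, and put $x_j=\rho\log(s_j/m)$. As a function of $\theta=x_j$, the left side of (\ref{Bethe}) is an odd increasing function $\cN(\theta)$. It is holomorphic near $\R$, with positive imaginary part just above $\R$. In particular $x_j>0$. We have $\cN=\mathsf K*n$, where $n$ is the odd step function with unit jumps at the $\pm x_j$.

Put $Z=2\pi\cN$, define the $\theta_h$ as in (\ref{DdV}), and let $n_\circ(\theta)=\frac12\sum_h\mathrm{sgn}(\theta-\theta_h)$. Then
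\begin{equation}
r:=n+n_\circ-\cN=-\pi^{-1}\im\mathfrak L(\theta+i0)
\end{equation}
is a sawtooth bounded by $\frac12$. By (\ref{Khat}), the function $\cN-G*(n_\circ-r)$ is fixed by $\mathsf K*$, and it is $O(e^{|\theta|})$. The only zeros of $1-\hat{\mathsf K}$ in $|\im k|\leqslant1$ are simple and lie at $\pm i$. So this function is a combination of $e^{\pm\theta}$ \cite[Section 11.2]{Tit}. Since it is odd and $\cN\sim\mathfrak am^\rho e^\theta$,
\begin{equation}\label{Nrep}
\cN=M\sinh\theta+G*(n_\circ-r).
\end{equation}
Shifting the contour gives (\ref{DdV}) with the stated bound.

For $m$ in a compact subset of $(0,\infty)$, (\ref{Nrep}) bounds $\mathfrak as_j^\rho-j$ uniformly in $j$, so the solutions form a compact subset of $\mathcal B$. Together with Lemmas \ref{IFT} and \ref{osc}, the continuity method gives existence for all $m$.

It remains to compute the double sum $\mathcal S$ in (\ref{energy}). Define
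\begin{equation}
\Sigma_X(f,f')=\int_{x>X}\int_{y<X}\mathsf K'(x-y)f(x)f'(y)\,\dd y\,\dd x,\qquad\text{so that}\qquad \partial_X\Sigma_X(f,f)=-f\,(\mathsf K*f)'.
\end{equation}
Two integrations by parts give $\mathcal S=\Sigma_0(n,n)$. For $\theta>0$, $n$ is the integer nearest to $(\cN-w/2)_+$. Integrating $n\cN'$, we get for large $X$
\begin{equation}\label{stress}
\mathcal S=\Sigma_X(n,n)+\tfrac12\big(\cN(X)-w/2\big)^2-\tfrac12r(X)^2.
\end{equation}
By (\ref{Khat}), $\int G=1-\frac1{2g}$ and $G\sim-\mathfrak d^{-1}e^{-\theta}$ at $+\infty$. So (\ref{DdV}) gives $\cN-w/2=f+o(e^{-\theta})$, where
\begin{equation}
f=\frac M2e^\theta-\frac w{4g}+\Big(\frac{F_w}{M\mathfrak d}-\frac M2\Big)e^{-\theta}.
\end{equation}

We may replace $n$ by $f+r$ and $\cN-w/2$ by $f$ in (\ref{stress}). By dominated convergence, the error is $o(1)$ as $X\to\infty$. Average over $X$ with a Gaussian weight whose center tends to infinity. In the weak-$*$ sense, $r(X+\cdot)\to0$ and $r^2(X+\cdot)\to\frac1{12}$. This handles all terms containing $r$ except its pairing with $e^\theta$. After the averaging, that pairing is $e^X\int r(x)\mathsf J(x-X)\,\dd x$, with $\mathsf J$ entire and $O(e^{-|x|/\rho})$ in strips. Shifting the contour shows that it is $O(e^{X-X/\rho})$, which tends to zero.

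Finally, $\Sigma_X(f,f)+\frac12f(X)^2$ does not depend on $X$, because $f-\mathsf K*f$ is constant. So only the square of the constant term and the product of the two exponentials contribute to it. Their coefficients are $\frac12(1-\int\mathsf K)=g$ and $1+2\int_0^\infty\mathsf K'(t)\,t\cosh t\,\dd t=-\mathfrak d$. Therefore
\begin{equation}
\mathcal S=\frac{w^2}{16g}-\frac1{24}-\frac{F_w}2+\frac{\mathfrak dM^2}4,
\end{equation}
which is the claim.
\end{proof}

\end{document}
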